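# Uniform symbolic topologies in excellent normal domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be an excellent normal domain of finite Krull dimension, of any characteristic. We prove that there is a constant $C$ such that $I^{(Cn)}\subseteq I^n$ for all ideals $I\subseteq R$ and all $n\ge1$. This settles the uniform symbolic topology problem of Huneke, Katz and Validashti for these rings, in particular for all complete normal local domains and all normal affine varieties. The theorem extends to geometrically unibranch domains, and it fails for domains that are only unibranch.

## 1. Introduction

Let $I$ be an ideal of a Noetherian ring $R$, and let $W$ be the complement of the union of its associated primes. The $n$th symbolic power of $I$ is $I^{(n)}=I^nR_W\cap R$. Swanson [Sw] proved that if the symbolic and adic topologies of $I$ are equivalent, then $I^{(Cn)}\subseteq I^n$ for all $n$, with $C$ depending on $I$.

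The ring $R$ has the *uniform symbolic topology property* (USTP) if one constant $C$ works for all $I$. Huneke, Katz and Validashti [HKV1] asked, for prime ideals, when singular rings have this property; see also [DDGHN, §3] and [P2, §1].

### Previous results

The main known cases, some of them for prime ideals only, are the following.

* Regular rings of finite dimension: Ein–Lazarsfeld–Smith [ELS], Hochster–Huneke [HH3], Ma–Schwede [MS] and Murayama [Mu].
* Isolated singularities that are $F$-finite, or essentially of finite type over a field of characteristic zero: Huneke–Katz–Validashti [HKV1].
* Certain finite subrings and abelian extensions of regular rings [HKV2, HK1], certain hypersurfaces [HK2], and diagonally $F$-regular algebras [CS].
* Normal domains of characteristic $p$, either $F$-finite or essentially of finite type over an excellent local ring, that have a finite extension which is strongly $F$-regular at all non-maximal primes: Polstra [P2].
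* $F$-finite strongly $F$-regular local domains, and local domains of klt type essentially of finite type over $\mathbb C$, with explicit constants: Luo–Polstra [LP].

All of these restrict the type of the singularities or the size of the singular locus. To our knowledge the problem was open even for normal affine varieties over $\mathbb C$.

### New results

A domain $R$ with normalization $S$ is *geometrically unibranch* if $\operatorname{Spec}S\to\operatorname{Spec}R$ is a universal homeomorphism. Normal domains are examples.

**Theorem A.** *Let $R$ be a quasi-excellent, geometrically unibranch domain of finite Krull dimension. There is an integer $C\geq 1$ such that*
$$I^{Cn}R_W\cap R\ \subseteq\ (IR_W\cap R)^n$$
*for every ideal $I\subseteq R$, every multiplicative set $W\subseteq R\setminus\{0\}$ and every $n\ge1$. In particular, $I^{(Cn)}\subseteq I^n$ for all $I$ and $n$.*

Thus USTP holds in every complete normal local domain, including those of mixed characteristic. It also holds in every normal domain essentially of finite type over a field or over $\mathbb Z$. Our proof does not give an explicit value of $C$.

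As an immediate consequence, if $P,Q$ are primes of $R$ with $P\subseteq Q^{(t)}$, then $P^{(Cn)}\subseteq Q^{(tn)}$. Polstra [P1] proved this for normal domains essentially of finite type over a field.

For varieties we obtain a complete criterion.

**Corollary B.** *A domain of dimension at least two and of finite type over an algebraically closed field has USTP if and only if its normalization is bijective on closed points.*

Example 8.1 gives a two-dimensional local hypersurface whose normalization is bijective on spectra but which does not have USTP. So "geometrically unibranch" cannot be weakened to "unibranch at every prime".

### Method

One step draws on a theorem of Bravo, Encinas and Guillán-Rial [BEG, Theorem 3.3] on the asymptotic Samuel function $\bar\nu$. In an equidimensional excellent ring containing a field, they prove $\bar\nu_P=\bar\nu_{PR_P}$ when $P$ lies in the top multiplicity locus and $R/P$ is regular. Their idea is to take a finite projection and read both functions off the coefficients of one minimal polynomial, using Hickel's formula [Hi]. Localization does not change that polynomial.

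We apply this idea to arbitrary ideals over a normal base (Section 5). This is the only step that uses the hypothesis on the branches of $R$. The outcome includes the inequality $\bar\nu_{PR_P}\le C\,\bar\nu_P$ for all primes $P$.

Our finite projection is the finite part of the Stein factorization of an alteration. To pass through the other part, which has connected fibres, we study functions of bounded degree on the alteration whose symbolic order tends to infinity. Their common zero locus turns out to be open and closed in every fibre (Section 6). Zariski's connectedness theorem then determines this locus (Section 7).

## 2. Results used

Call a ring *admissible* if it is quasi-excellent and of finite Krull dimension. Admissibility passes to algebras of finite type, and so does the existence of a dualizing complex. A ring with a dualizing complex is universally catenary.

For a module $M$, an ideal $I$ and a ring element $w$, write
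$$IM:w^\infty=\{s\in M: w^ts\in IM\text{ for some }t\}.$$
A bar denotes integral closure of ideals, for which our reference is [SH]. We use the following five results.

**(F1) Uniform Artin–Rees and Briançon–Skoda** ([Hu]; in this generality [MMRS]). Let $G$ be admissible. For finitely generated modules $M'\subseteq M$ there is $\ell$ such that $J^nM\cap M'\subseteq J^{n-\ell}M'$ for all ideals $J$ and all $n\ge\ell$. If $G$ is reduced, there is $b\geq1$ such that $\overline{J^{bn}}\subseteq J^n$ for all $J$ and $n$.

**(F2) Gabber's weak local uniformization** [ILO, Exp. VII, Thm. 1.1 and Exp. II, Thm. 3.2.1]. Let $R$ be a quasi-excellent domain. There is a proper, surjective, generically finite morphism $Y\to\operatorname{Spec}R$, with $Y$ integral, that has the following property. Zariski locally on $Y$, it factors through regular integral schemes that are of finite type, dominant and generically finite over $R$.

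We may normalize $Y$ and refine the cover. Then $Y$ is covered by finitely many nonempty affine opens $\operatorname{Spec}B_j$ with inclusions
$$R\subseteq A_j\subseteq B_j,$$
where each $A_j$ is a regular domain of finite type over $R$.

**(F3) Dualizing complexes** [Ly, Theorem 6.5]. An admissible ring has a faithfully flat étale algebra that admits a dualizing complex.

**(F4) Cohomology annihilators** ([DLT] together with [IT, Theorem 4.3]). Let $G$ be admissible and let $z\in G$ be such that $G_z$ is regular. There is $q\ge1$ such that a fixed power of $z$ kills $\operatorname{Ext}^q_G(M,M')$ for all finitely generated $M,M'$.

**(F5) Big Cohen–Macaulay algebras.** Every complete local domain $\Lambda$ has a balanced big Cohen–Macaulay algebra $\mathcal B$ such that $\overline{\mathfrak a^h}\subseteq\mathfrak a\mathcal B$ whenever $h\geq 1$ and $\mathfrak a\subseteq\Lambda$ is generated by at most $h$ elements.

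* In characteristic $p$, take $\Lambda^+$; see [HH1] and [HH2, Theorem 7.1].
* In mixed characteristic, take the $p$-adic completion of $\Lambda^+$; see [Bh] and [RS, Corollary 5.1].
* In equal characteristic zero, take the algebra of [AS, §7]. It is an ultraproduct of absolute integral closures in positive characteristic, and the containment passes to it by Łoś's theorem.

Big Cohen–Macaulay algebras over $\Lambda$ are solid [Ho, Corollary 2.4]. Thus there is a $\Lambda$-linear map $\varphi:\mathcal B\to\Lambda$ with $\varphi(1)\ne0$.

## 3. Symbolic multipliers in all characteristics

In this section $G$ is an admissible domain with a dualizing complex, and $z\in G$ is a nonzero element such that $G_z$ is regular.

Proposition 3.2 is a characteristic-free form of the Jacobian multiplier theorems in [HH3, HKV1]. The use of big Cohen–Macaulay algebras follows Murayama's treatment of regular rings [Mu].

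**Lemma 3.1.** *There is $a\ge1$ with the following property. Let $\mathfrak m\subset G$ be a maximal ideal of height $d$, and let $\mathcal B$ be a $G_{\mathfrak m}$-module with $H^i_{\mathfrak m}(\mathcal B)=0$ for $i\ne d$. Then $z^a\operatorname{Tor}_1^G(M,\mathcal B)=0$ for every Artinian $G_{\mathfrak m}$-module $M$.*

*Proof.* Let $z^{a_1}$ kill $\operatorname{Ext}^q$ as in (F4). For finitely generated $M$, it kills $\operatorname{Ext}^1(\Omega^{q-1}M,\Omega^qM)$, where $\Omega$ denotes syzygies. So multiplication by $z^{a_1}$ on $\Omega^{q-1}M$ factors through a free module, and $z^{a_1}$ kills $\operatorname{Tor}_q(M,-)$. By direct limits, it kills $\operatorname{Tor}_q$ of any two $G$-modules.

Let $D$ be a dualizing complex, shifted so that its generic stalk lies in degree $0$. Since $G_z$ is a regular domain, $D_z$ is an invertible module in degree $0$. Its identity map therefore factors through some $G_z^{\oplus r}$. Homomorphisms in $D^b_{\rm coh}(G)$ commute with localization. Hence $z^{a_2}\,\mathrm{id}_D$ factors through $G^{\oplus r}$ for some $a_2$. The integers $q,a_1,a_2$ do not depend on $\mathfrak m$ or $\mathcal B$.

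Let $E$ be the injective hull of $G/\mathfrak m$, so that $E\cong R\Gamma_{\mathfrak m}(D)[d]$. Multiplication by $z^{a_2}$ on $E\otimes^L\mathcal B$ factors through $R\Gamma_{\mathfrak m}(\mathcal B)^{\oplus r}[d]$, which is concentrated in degree $0$. Hence $z^{a_2}\operatorname{Tor}_i(E,\mathcal B)=0$ for $i\geq1$.

An Artinian $G_{\mathfrak m}$-module $M$ fits in an exact sequence $0\to M\to E^{\oplus t}\to M'\to0$ with $M'$ Artinian. This gives exact sequences
$$\operatorname{Tor}_{i+1}(M',\mathcal B)\to\operatorname{Tor}_i(M,\mathcal B)\to\operatorname{Tor}_i(E,\mathcal B)^{\oplus t}.$$
By descending induction on $i$, the element $z^{a_1+(q-i)a_2}$ kills $\operatorname{Tor}_i(M,\mathcal B)$ for all such $M$ and $1\le i\le q$. Take $i=1$. ∎

**Proposition 3.2.** *There is $c\ge1$ such that, for all ideals $I\subseteq G$, all $w\in G$ and all $n\ge1$,*
$$z^{cn}\,(I^{cn}:w^\infty)\subseteq(I:w^\infty)^n.$$
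*Any larger $c$ also works.*

*Proof.* Let $h=\max(1,\dim G)$, let $a$ be as in Lemma 3.1, and put $J=I:w^\infty$. We show that
$$z^{an}f\in\overline{J^n}\qquad\text{for all } f\in I^{hn}:w^\infty. \tag{1}$$
Applying this with $bn$ in place of $n$, where $b$ is as in (F1), gives the proposition with $c=b\max(a,h)$.

We check (1) at each maximal ideal $\mathfrak m$. If $w\notin\mathfrak m$, then $f\in I^{hn}G_{\mathfrak m}\subseteq J^nG_{\mathfrak m}$. So assume $w\in\mathfrak m$.

Let $\mathfrak q$ be a minimal prime of $\widehat{G_{\mathfrak m}}$. Let $\Lambda=(\widehat{G_{\mathfrak m}}/\mathfrak q)[g]$, where $g$ is an $n$th root of $f$ in an algebraic closure of the fraction field. Integral dependence can be tested after completion, modulo all minimal primes, and after a finite extension of domains [SH, 1.1.5, 1.6.1, 1.6.2]. So it suffices to prove (1) in each such $\Lambda$.

The ring $\Lambda$ is a complete local domain. Its dimension is $\operatorname{ht}\mathfrak m$, because the universally catenary domain $G_{\mathfrak m}$ is formally equidimensional. Take $\mathcal B$ and $\varphi$ from (F5). Then Lemma 3.1 applies to $\mathcal B$.

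*Step 1: $w^tg\in I\mathcal B$ for some $t$.* Let $\mathfrak p$ be a prime of $\Lambda$ with $w\notin\mathfrak p$. It is not maximal, so its residue field is infinite. Hence there is an ideal $\mathfrak a\subseteq I\Lambda$ with at most $h$ generators such that $\mathfrak a\Lambda_{\mathfrak p}$ is a reduction of $I\Lambda_{\mathfrak p}$.

Since $g^n\in I^{hn}\Lambda_{\mathfrak p}$, the element $g$ is integral over $\mathfrak a^h\Lambda_{\mathfrak p}$. So $ug\in\overline{\mathfrak a^h}\subseteq I\mathcal B$ for some $u\notin\mathfrak p$. Thus every prime containing the ideal $\{u\in\Lambda:ug\in I\mathcal B\}$ contains $w$, which proves the claim.

*Step 2: $z^ag\in(J+\mathfrak m^j)\mathcal B$ for all $j$.* Put $Q=(J+\mathfrak m^j)G_{\mathfrak m}$, and tensor the exact sequence
$$0\to G_{\mathfrak m}/(Q:w^t)\xrightarrow{\,w^t\,}G_{\mathfrak m}/Q\to G_{\mathfrak m}/(Q,w^t)\to0$$
with $\mathcal B$. By Step 1, the class of $g$ in $\mathcal B/(Q:w^t)\mathcal B$ comes from $\operatorname{Tor}_1(G_{\mathfrak m}/(Q,w^t),\mathcal B)$. Lemma 3.1 gives $z^ag\in(Q:w^t)\mathcal B$.

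Multiplication by $w^t$ is injective on $G/J$. By the ordinary Artin–Rees lemma there is $j_0$ such that $Q:w^t\subseteq(J+\mathfrak m^{j-j_0})G_{\mathfrak m}$ for all $j\ge j_0$. The claim follows.

*Step 3.* By Step 2, $(z^{an}f)^k=(z^ag)^{nk}$ lies in $(J^{nk}+\mathfrak m^j)\mathcal B$ for all $j$ and $k$. Applying $\varphi$ and Krull's intersection theorem gives
$$\varphi(1)\,(z^{an}f)^k\in J^{nk}\Lambda\qquad\text{for all }k.$$
Since $\varphi(1)\neq 0$, we get $z^{an}f\in\overline{J^n\Lambda}$ by [SH, 6.8.12]. ∎

## 4. Null sequences

From here through Corollary 7.2, $R$ is an admissible, geometrically unibranch domain with a dualizing complex. Fix an arbitrary sequence of pairs $(I_i,w_i)_{i\ge1}$, where $I_i$ is an ideal of $R$ and $w_i\in R$.

Let $\widetilde R=\prod_{i\ge1}R$, with $R$ embedded diagonally. For an $R$-module $M$, put $\widetilde M=M\otimes_R\widetilde R$. If $M$ is finitely generated, then $\widetilde M=\prod_iM$. In general, by direct limits, $\widetilde M$ is the module of sequences in $M$ whose terms all lie in one finitely generated $R$-submodule.

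**Definition.** Let $s=(s_i)\in\widetilde M$, and let $M_0\subseteq M$ be a finitely generated submodule containing every $s_i$. We call $s$ *null* if there are integers $k_i\ge0$ with $k_i\to\infty$ such that
$$s_i\in I_i^{k_i}M_0:w_i^\infty\qquad\text{for all }i.$$
Write $N(M)$ for the set of null sequences.

The definition does not depend on $M_0$. Indeed, any two choices lie in a third. For $M_0\subseteq M_1$, (F1) gives
$$I_i^kM_0\subseteq I_i^kM_1\cap M_0\subseteq I_i^{k-\ell}M_0\qquad(k\geq \ell),$$
with $\ell$ independent of $i$ and $k$. By rounding down, we may always take the exponents to be multiples of a given integer.

**Lemma 4.1.**

1. *$N(M)$ is an $\widetilde R$-submodule of $\widetilde M$, and $R$-linear maps take null sequences to null sequences.*
2. *If $M'\subseteq M$, then $N(M')=N(M)\cap\widetilde{M'}$.*
3. *If $B\supseteq R$ is a domain, then $N(B)$ is an ideal of $\widetilde B$, and $N(B_\beta)=N(B)_\beta$ for $0\neq\beta\in B$.*

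*Proof.* Part 1 is clear, and part 2 is the independence of $M_0$. Multiplication by an element of $B$ is $R$-linear, so $N(B)$ is an ideal by part 1. Likewise $N(B)_\beta\subseteq N(B_\beta)$. Conversely, let $s\in N(B_\beta)$. Its terms lie in a finitely generated $R$-module, so $\beta^ts\in\widetilde B$ for some $t$. By part 2, $\beta^ts\in N(B)$. ∎

## 5. Finite projections

Let $S$ be the normalization of $R$. It is finite over $R$.

**Proposition 5.1.** *Let $S\subseteq S_1$ be a finite extension of domains. Then $V(N(S_1))\subseteq\operatorname{Spec}\widetilde{S_1}$ is the full preimage of $V(N(R))\subseteq\operatorname{Spec}\widetilde R$.*

*Proof.* We first compare $S_1$ with $S$. Let $K\subseteq L$ be their fraction fields and $r=[L:K]$. For $x\in S_1$, let
$$Z^r+a_1(x)Z^{r-1}+\dots+a_r(x)$$
be the characteristic polynomial of multiplication by $x$ on $L$ over $K$. Its coefficients lie in $S$, because $S$ is normal. Its roots are the elements $\sigma(x)$, for $K$-embeddings $\sigma:L\to\overline K$.

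Let $S_2$ be the finite $S$-algebra generated by all the $\sigma(S_1)$, and let $b$ be the constant of (F1) for $S$. Suppose $w^tx\in I^{bk}S_1$, where $I\subseteq R$ and $w\in R$. Then $w^t\sigma(x)\in I^{bk}S_2$ for every $\sigma$. Hence, for $1\le j\le r$,
$$w^{tj}a_j(x)\in I^{bk}S_2\cap S\subseteq\overline{I^{bk}S}\subseteq I^kS.$$

It follows that if $s\in N(S_1)$, then each sequence $(a_j(s_i))_i$ lies in $N(S)$. By the Cayley–Hamilton theorem, $s^r\in N(S)\widetilde{S_1}$. Also $N(S)\subseteq N(S_1)$. So $V(N(S_1))$ is the preimage of $V(N(S))$.

It remains to compare $S$ with $R$. The map $\widetilde R/N(R)\to\widetilde S/N(S)$ is finite, and it is injective by Lemma 4.1(2). So $V(N(S))$ maps onto $V(N(R))$. Since $R$ is geometrically unibranch, $\operatorname{Spec}\widetilde S\to\operatorname{Spec}\widetilde R$ is bijective. Hence $V(N(S))$ is the full preimage of $V(N(R))$. ∎

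## 6. Regular charts

Let $A=R[x_1,\dots,x_p]\supseteq R$ be a regular domain of finite type over $R$. Let $A_{\le e}$ be the $R$-span of the monomials of degree at most $e$ in these generators. Thus $A_{\le0}=R$. Put
$$G=\bigoplus_{e\ge0}A_{\le e}\,z^e=R[z,x_1z,\dots,x_pz]\subseteq A[z].$$
This is an admissible domain with a dualizing complex, and $G_z=A[z,z^{-1}]$ is regular. Let $c$ be given by Proposition 3.2.

For $I\subseteq R$ and $w\in R$, the ideal $IG:w^\infty$ is homogeneous, with degree $e$ part $(IA_{\le e}:w^\infty)z^e$. Proposition 3.2 therefore gives
$$s\in I^{cn}A_{\le e}:w^\infty\quad\Longrightarrow\quad s\,z^{e+cn}\in(IG:w^\infty)^n. \tag{2}$$
On $A$, the multiplier $z^{cn}$ only contributes a bound on degrees. We draw three consequences.

**Lemma 6.1.** *Let $\mathfrak e$ be the ideal of $A$ generated by $IA_{\le2c}:w^\infty$. Then every $f\in I^{2cn}:_Rw^\infty$ lies in $\mathfrak e^n$.*

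*Proof.* By (2), $fz^{2cn}\in(IG:w^\infty)^{2n}$. So $fz^{2cn}$ is a sum of products of $2n$ homogeneous elements of $IG:w^\infty$ whose degrees add up to $2cn$. In each product, at least $n$ factors have degree at most $2c$. Set $z=1$. ∎

**Lemma 6.2.** *If $B\supseteq A$ is a domain, then $N(B)=N(A)\widetilde B$.*

*Proof.* The inclusion $\supseteq$ is clear. Let $s\in N(B)$, with all terms in $M_0=Rm_1+\dots+Rm_t\subseteq B$.

The $A$-module $AM_0$ is finitely generated and torsion-free. So there is an $A$-linear injection $\iota:AM_0\to A^{\oplus r}$. Choose $e$ with $\iota(M_0)\subseteq A_{\le e}^{\oplus r}$. Let $H\subseteq G^{\oplus r}$ be the graded submodule generated by the elements $\iota(m_l)z^e$. By (F1) there is $n\geq 1$ such that
$$J^nG^{\oplus r}\cap H\subseteq JH\qquad\text{for all ideals }J\subseteq G.$$

Choose $k_i\to\infty$ with $s_i\in I_i^{cnk_i}M_0:w_i^\infty$, and put $J_i=I_i^{k_i}G:w_i^\infty$. Applying (2) to each coordinate of $\iota(s_i)$ gives
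$$\iota(s_i)z^{e+cn}\in J_i^nG^{\oplus r}\cap H\subseteq J_iH.$$
Take components of degree $e+cn$ and use the injectivity of $\iota$. We obtain
$$s_i=\sum_{l=1}^t a_{l,i}\,m_l,\qquad a_{l,i}\in I_i^{k_i}A_{\le cn}:w_i^\infty.$$
The module $A_{\le cn}$ is finitely generated and does not depend on $i$. So each sequence $(a_{l,i})_i$ lies in $N(A)$. ∎

**Lemma 6.3.** *Let $\widetilde R\to\kappa$ be a homomorphism to a field. Let $\mathfrak n$ be the ideal generated by $N(A)$ in $A_\kappa=\widetilde A\otimes_{\widetilde R}\kappa$. Then $\mathfrak n=\mathfrak n^2$, and $V(\mathfrak n)$ is open and closed in $\operatorname{Spec}A_\kappa$.*

*Proof.* Let $s\in N(A)$. Choose $e$ and $k_i\to\infty$ with $s_i\in I_i^{2ck_i}A_{\le e}:w_i^\infty$. Put
$$F=A_{\le e+2c},\qquad F_i=I_i^{k_i}F:w_i^\infty\subseteq F.$$
By (2) with $n=2$, each $s_i$ is a finite sum $\sum_\alpha u_{i\alpha}v_{i\alpha}$ with $u_{i\alpha},v_{i\alpha}\in F_i$. The number of terms may grow with $i$, so we pass to tensors. Put
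$$\tau_i=\sum_\alpha u_{i\alpha}\otimes v_{i\alpha}\in F\otimes_RF.$$

Let $m_1,\dots,m_t$ generate $F$. Expanding either the second or the first factors in these generators gives
$$\tau_i=\sum_{l=1}^tp_{l,i}\otimes m_l=\sum_{l=1}^tm_l\otimes q_{l,i},\qquad p_{l,i},\,q_{l,i}\in F_i.$$
The sequences $p_l=(p_{l,i})_i$ and $q_l=(q_{l,i})_i$ lie in $N(F)$. Under the identification $\prod_i(F\otimes_RF)=\widetilde F\otimes_{\widetilde R}\widetilde F$, the sequence $\tau=(\tau_i)$ satisfies
$$\tau=\sum_lp_l\otimes m_l=\sum_lm_l\otimes q_l.$$

Let $U$ be the $\kappa$-span of the image of $N(F)$ in $F_\kappa=\widetilde F\otimes_{\widetilde R}\kappa$. The image of $\tau$ in $F_\kappa\otimes_\kappa F_\kappa$ lies in
$$(U\otimes_\kappa F_\kappa)\cap(F_\kappa\otimes_\kappa U)=U\otimes_\kappa U.$$
Multiplication $F_\kappa\otimes_\kappa F_\kappa\to A_\kappa$ sends $U\otimes U$ into $\mathfrak n^2$, and it sends the image of $\tau$ to the image of $s$. Hence $\mathfrak n=\mathfrak n^2$.

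The ring $A_\kappa=A\otimes_R\kappa$ is of finite type over $\kappa$, hence Noetherian. So $\mathfrak n$ is generated by an idempotent. ∎

## 7. Proof of Theorem A

Fix a normal $Y$ and rings $R\subseteq A_j\subseteq B_j$ as in (F2). Fix generators of each $A_j$, and one constant $c$ for which (2) holds for all the $A_j$. None of these choices depends on the sequence $(I_i,w_i)$.

**Proposition 7.1.** *For every sequence $(I_i,w_i)$ and every $j$,*
$$N(B_j)\subseteq\sqrt{N(R)\widetilde{B_j}}.$$

*Proof.* Let $S_1=\Gamma(Y,\mathcal O_Y)$. It is a domain, finite over $R$, and it contains $S$ because $Y$ is normal. By Zariski's connectedness theorem [St, Tag 03H0], the proper morphism $Y\to\operatorname{Spec}S_1$ has geometrically connected fibres. Its base change
$$\rho:\widetilde Y=Y\times_{\operatorname{Spec}R}\operatorname{Spec}\widetilde R\longrightarrow\operatorname{Spec}\widetilde{S_1}$$
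is therefore a closed map with connected fibres.

By Lemma 4.1(3), there is a closed set $T\subseteq\widetilde Y$ such that $T\cap\operatorname{Spec}\widetilde B=V(N(B))$ for every nonempty affine open $\operatorname{Spec}B\subseteq Y$.

*The set $T$ is a union of fibres of $\rho$.* By Lemma 6.2, $T\cap\operatorname{Spec}\widetilde{B_j}$ is the preimage of $V(N(A_j))$. By Lemma 6.3, $T$ therefore meets each fibre of $\widetilde Y\to\operatorname{Spec}\widetilde R$ in an open and closed subset of that fibre. Each fibre of $\rho$ is a connected subspace of such a fibre. So it is either contained in $T$ or disjoint from $T$.

*The image $\rho(T)$ equals $V(N(S_1))$.* By Lemma 4.1(2), there are injective ring maps
$$\widetilde{S_1}/N(S_1)\longrightarrow\widetilde{B_j}/N(B_j).$$
An injective ring map has dense image on spectra. So $\rho(T)$ is a dense subset of $V(N(S_1))$. It is also closed.

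Thus $T=\rho^{-1}(V(N(S_1)))$. By Proposition 5.1, $T$ is the full preimage of $V(N(R))$. On $\operatorname{Spec}\widetilde{B_j}$ this says $V(N(B_j))=V(N(R)\widetilde{B_j})$. ∎

**Corollary 7.2.** *There is $m\ge1$ such that, for all $j$, all ideals $I\subseteq R$ and all $w\in R$,*
$$s\in I^m(A_j)_{\le2c}:w^\infty\quad\Longrightarrow\quad s^m\in(I:w^\infty)B_j.$$

*Proof.* The statement persists when $m$ increases, so we may fix $j$. Suppose that no $m$ works. Then for each $i\ge1$ there are $I_i,w_i,s_i$ with
$$s_i\in I_i^{\,i}(A_j)_{\le2c}:w_i^\infty,\qquad s_i^{\,i}\notin(I_i:w_i^\infty)B_j.$$
For this sequence of pairs, $s=(s_i)$ lies in $N(B_j)$. By Proposition 7.1, some power $s^\mu$ is a finite sum $\sum_lr_l\beta_l$ with $r_l\in N(R)$ and $\beta_l\in\widetilde{B_j}$.

For large $i$, the $i$th term of every $r_l$ lies in $I_i:w_i^\infty$. So $s_i^\mu\in(I_i:w_i^\infty)B_j$ for all large $i$. This is a contradiction once $i\ge\mu$. ∎

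**Proof of Theorem A.** It suffices to find $C$ such that
$$I^{Cn}:w^\infty\subseteq(I:w^\infty)^n\qquad\text{for all }I,\ w,\ n. \tag{3}$$
Indeed, if $f\in I^{Cn}R_W\cap R$, then $wf\in I^{Cn}$ for some $w\in W$, and $I:w^\infty\subseteq IR_W\cap R$.

Take a faithfully flat étale $R$-algebra $R'$ with a dualizing complex, by (F3). It is reduced, and the normal scheme $\operatorname{Spec}(S\otimes_RR')$ maps to $\operatorname{Spec}R'$ by a universal homeomorphism. Hence $R'$ is a finite product of admissible, geometrically unibranch domains. Both sides of (3) commute with flat base change, and containments descend along faithfully flat maps. So we may assume that $R$ has a dualizing complex.

Let $m$ be as in Corollary 7.2. Put $J=I:w^\infty$, and let $f\in I^{2cm^2n}:w^\infty$.

Let $v$ be a discrete valuation of the fraction field of $R$ that is nonnegative on $R$. Extend it to the function field of $Y$. Since $Y$ is proper over $R$, the extension is nonnegative on some $B_j$.

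Let $\mathfrak e\subseteq A_j$ be the ideal generated by $I^m(A_j)_{\le2c}:w^\infty$. Lemma 6.1, applied to the ideal $I^m$ and the integer $mn$, gives $f\in\mathfrak e^{mn}$. Corollary 7.2 gives $m\,v(\mathfrak e)\ge v(J)$. Hence $v(f)\ge n\,v(J)$.

By the valuative criterion for integral closure,
$$I^{2cm^2n}:w^\infty\subseteq\overline{J^n}\qquad\text{for all }n.$$
With $b$ as in (F1) for $R$, the containment (3) holds for $C=2bcm^2$. ∎

## 8. The hypothesis on branches

**Proof of Corollary B.** Let $R$ be the given domain and $S$ its normalization. Suppose that the normalization is bijective on closed points. Since the ground field is algebraically closed, the diagonal of $\operatorname{Spec}(S\otimes_RS)$ contains every closed point, and so it is the whole space. The normalization is then finite, surjective and universally injective, and Theorem A applies.

The converse is the known obstruction from going down; see [P2, §2.2]. We include the argument. Let $\mathfrak n_1\ne\mathfrak n_2$ be maximal ideals of $S$ over the same maximal ideal of $R$, and let $u\ne0$ lie in the conductor.

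Since $\operatorname{ht}\mathfrak n_1\ge2$, we can choose $a\in\mathfrak n_1$ outside $\mathfrak n_2$ and outside the minimal primes of $uS$. Let $Q\subseteq\mathfrak n_1$ be a minimal prime of $aS$, and put $P=Q\cap R\subseteq\mathfrak n_2$. Then $u\notin Q$, so $R_P=S_Q$ and $ua^k\in P^{(k)}$ for all $k$. If $P^{(Cn)}\subseteq P^n$ for all $n$, then $u\in\bigcap_n\mathfrak n_2^nS_{\mathfrak n_2}=0$, a contradiction. ∎

**Example 8.1.** Let
$$S=\mathbb C[x,y]_{(x,y)},\qquad u=y^2-x^2-x^3,\qquad R=\mathbb C[x]_{(x)}+uS.$$
With $t=yu$, the ring $R$ is the local ring at the origin of the surface $t^2=u^2(u+x^2+x^3)$. Its normalization is $S$.

The map $\operatorname{Spec}S\to\operatorname{Spec}R$ is an isomorphism off $V(u)$. It maps the two points of $\operatorname{Spec}S/uS$ to the two points of $\operatorname{Spec}\mathbb C[x]_{(x)}$. So it is a homeomorphism, and $R$ is unibranch at every prime. In particular, the symbolic and adic topologies of each ideal of $R$ are equivalent [P2, §2.2].

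Nevertheless, *$R$ does not have USTP, even for prime ideals.* Let $\phi=x\sqrt{1+x}\in\mathbb C[[x]]$, so that $u=(y-\phi)(y+\phi)$. Every $r\in R$ satisfies $r(x,\phi)=r(x,-\phi)$.

For $k\ge2$, choose a polynomial $\phi_k\equiv\phi\pmod{x^k}$. Put $g=y-\phi_k$ and $P=gS\cap R$. Let $v$ be the monomial valuation on $\mathbb C[[x,y+\phi]]$ with $v(x)=1$ and $v(y+\phi)=k$. Then $v(g)=1$ and $v(u)=k+1$.

If $r\in P$, then $r(x,-\phi)=r(x,\phi)\in(x^k)$. Thus $v(P)\ge k$. Since $u\notin gS$, we have $R_P=S_{gS}$, and so $ug^n\in P^{(n)}$ for all $n$.

If $P^{(Cn)}\subseteq P^n$ for all $n$, then $k+1+Cn\ge kn$ for all $n$, which forces $C\ge k$. As $k$ is arbitrary, no uniform constant exists.
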